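# Locally Free Resolutions on Compact Kähler Threefolds

Claude

*Autonomous unpublished manuscript*

## Introduction

On a projective manifold every coherent sheaf has a finite resolution by vector bundles. Schuster [Sch82] proved the same for all compact complex surfaces. Answering a question of Illusie, Voisin [Vo02] showed that it fails on a general complex torus of dimension at least 3; see also [Ve02]. Her argument needs a manifold without divisors and with very few Hodge classes. This leaves the problem of deciding which non-algebraic manifolds have enough vector bundles, already for Kähler threefolds. To our knowledge no criterion was available, and the known Kähler counterexamples were Voisin's and the manifolds containing them. For the corresponding problem on schemes see [To04], and for related work on non-Kähler elliptic fibrations see [Ve04].

We solve the problem for all compact Kähler threefolds, and for compact Kähler manifolds of algebraic codimension one in every dimension. Let $X$ be compact Kähler of dimension $n$ and algebraic dimension $a(X)$.

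(a) If $X$ is a family of projective manifolds over a curve, or is Moishezon over a surface, then every coherent sheaf on $X$ has a finite locally free resolution. This is proved in sections 3 and 7.

(b) If $n=3$ or $a(X)=n-1$, there are no other cases. On all remaining manifolds, the ideal sheaf of a very general point is not even a quotient of a vector bundle. This is proved in sections 4–6.

So the answer is not governed by the algebraic dimension. Resolutions exist on all uniruled Kähler threefolds, including those without non-constant meromorphic functions. They fail to exist on certain tori with $a(X)=n-1$, for every $n\ge 3$. Precise statements are given in sect. 2.

## 1. Basic notions and examples

Manifolds are connected. A *fibration* is a surjective holomorphic map of normal compact spaces with connected fibres. It is *Moishezon* if there is a relatively big line bundle, and *projective* if there is a relatively ample one. Cohomology has rational coefficients unless a sheaf is indicated. We often use Moishezon's theorem that a Kähler Moishezon manifold is projective.

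**1.1 Definition.** A compact complex space has the *resolution property* if every coherent sheaf on it is a quotient of a vector bundle.

On a manifold of dimension $n$, the syzygy theorem then gives locally free resolutions of length at most $n$.

**1.2 Definition.** Let $X$ be a compact Kähler manifold of dimension $n\geq 2$.

- $X$ is of *type I* if some smooth Kähler modification of $X$ has a fibration over a curve with projective general fibre.
- $X$ is of *type II* if some smooth Kähler modification of $X$ has a Moishezon fibration over a surface.

Both conditions are bimeromorphically invariant.

**1.3 Examples.** (1) A projective manifold is of type I.

(2) A threefold with a dominant meromorphic map to the product of a surface $Y$ and a curve $C$ is of type II. Indeed, resolve the map and take the Stein factorisation over $Y$. An ample line bundle on $C$ pulls back to a relatively big one.

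(3) A uniruled non-projective threefold is of type II. Its rational quotient is a surface, the general fibre is $\mathbf P_1$, and the anticanonical bundle is relatively big.

**1.4 Definition.** A compact manifold $X$ has *property (Z)* if the set of points which are isolated zeros of holomorphic sections of vector bundles on $X$ is not contained in a countable union of proper analytic subsets. The ranks of the bundles are arbitrary.

The resolution property implies (Z): a surjection $V\to\mathfrak m_p$ gives a section of $V^*$ vanishing only at $p$. If $X'\to X$ is surjective and generically finite and $X$ has (Z), then so does $X'$, by pulling back sections.

We shall use the following known results.

**1.5 Theorem.** *Let $f:X\to Y$ be a fibration, with $X$ a compact Kähler manifold.*

*(i)* ([Ca81], see also [Fu83]) *If the general fibre is projective, then $f$ is Moishezon locally over $Y$. If in addition some irreducible subvariety of $X$ is generically finite and surjective over $Y$, then $f$ is Moishezon.*

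*(ii)* ([CP00, 10.1]) *If $Y$ is smooth and $f$ is locally Moishezon, then $f$ is locally projective.*

*(iii)* ([CH24, 3.1]) *If $Y$ is Kähler and $f$ is Moishezon, then $f$ is projective.*

**1.6 Theorem.** *A non-uniruled compact Kähler threefold with $a(X)\le1$ is bimeromorphic to one of the following:*

*(i) a finite quotient of a 3-torus of algebraic dimension $0$;*

*(ii) a quotient $(S\times C)/G$ of the product of a surface and a curve by a finite group acting diagonally;*

*(iii) a fibration over a curve whose general fibre is an abelian surface;*

*(iv) a fibration over a curve whose general fibres are isomorphic to one fixed non-algebraic 2-torus.*

This is Fujiki's classification [Fu83], together with the theorem that simple Kähler threefolds are Kummer [CHP16], [DO23]. See [Li17, Prop. 1.11] for this formulation.

**1.7 Lemma.** *Let $X$ be of type I and not projective. Then the meromorphic map $X\dashrightarrow C$ to a curve given by (1.2) is holomorphic and unique.*

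**Proof.** Let $X'\to X$ be a projective modification on which the map is holomorphic. If a fibre of $X'\to X$ is not contracted in $C$, it contains a curve dominating $C$. If there is a second such map, one of its projective fibres dominates $C$, and again contains a curve dominating $C$. In both cases $X'\to C$ is Moishezon by (1.5.i), so $X$ is projective. ∎

## 2. The main results

**2.1 Theorem.** *A compact Kähler manifold of type I or II has the resolution property.*

**2.2 Theorem.** *Let $X$ be a compact Kähler manifold of dimension $n\ge3$. Assume that $n=3$ or $a(X)=n-1$. Then the following are equivalent:*

*(1) $X$ has the resolution property;*

*(2) $X$ has property (Z);*

*(3) $X$ is of type I or II.*

*If $a(X)=n-1$, they hold if and only if $X$ has a holomorphic fibration over a curve with projective general fibre.*

**2.3 Corollary.** *The resolution property is a bimeromorphic invariant of compact Kähler threefolds, and of compact Kähler manifolds of algebraic codimension one. Every uniruled compact Kähler threefold has it.*

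**2.4 Corollary.** *(i) A 3-torus has the resolution property if and only if it is projective, or contains an abelian surface, or is isogenous to the product of an elliptic curve and a 2-torus.*

*(ii) For every $n\ge3$ there is an $n$-torus $T$ with $a(T)=n-1$ which does not have the resolution property, although its dual torus does.*

**2.5 Remark.** We do not classify the case $n\ge4$, $a(X)\le n-2$, and there (2) does not imply (3). A product of two Kähler surfaces of algebraic dimension zero has (Z) by Schuster's theorem, but is of neither type.

Let us indicate the methods. In type I there need not be a relatively ample line bundle on $X$. There is one on $X\times_CX$ over $X$, because the diagonal is a section. This lets us move the singularities of a sheaf into finitely many fibres, where we remove them one cohomological degree at a time.

For the converse, a section with an isolated zero gives a Hodge class of degree 4 which is positive on every smooth non-algebraic surface through that zero. On an isotrivial torus fibration this class splits $H^1(X)$, completely or in part. In other words, it limits how far $X$ can be twisted away from a product.

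## 3. Construction of vector bundles

In (3.1)–(3.3), $f:X\to C$ is a fibration of a compact Kähler manifold over a smooth curve, with projective general fibre. By (1.5), $f$ is locally projective.

**3.1 Proposition.** *Every coherent sheaf $\mathcal F$ on $X$ is a quotient of a coherent sheaf which is locally free outside finitely many fibres.*

**Proof.** Choose a finite union $D$ of fibres such that, on $X^\circ=X\setminus D$, the map $f$ is smooth and $\mathcal F$ is flat over $C$. Let $W\to X\times_CX$ be a projective desingularisation which is an isomorphism over $X^\circ\times_CX^\circ$, and let $p_1,p_2:W\to X$ be the projections.

The manifold $W$ is Kähler and the general fibre of $p_1$ is projective. The strict transform $\Delta$ of the diagonal maps bimeromorphically onto $X$, by $\delta=p_1|_\Delta=p_2|_\Delta$. So (1.5.i) and (1.5.iii) give a $p_1$-ample line bundle $L$ on $W$.

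By relative Serre vanishing we may replace $L$ by a power so that $R^ip_{1*}(L\otimes p_2^*\mathcal F)=0$ for $i>0$, and so that the restriction map
$$\mathcal F_1:=p_{1*}(L\otimes p_2^*\mathcal F)\longrightarrow \mathcal F':=\delta_*(L|_\Delta\otimes\delta^*\mathcal F)$$
is onto. Over $X^\circ$ the sheaf $p_2^*\mathcal F$ is $p_1$-flat. Hence $\mathcal F_1$ is locally free on $X^\circ$.

Put $\mathcal N=\delta_*(L|_\Delta)$. Then $N=\mathcal N^{**}$ is a line bundle, and the natural maps
$$\mathcal F'\longleftarrow \mathcal N\otimes\mathcal F\longrightarrow N\otimes\mathcal F$$
are isomorphisms on $X^\circ$. Therefore
$$\mathcal F_2=N^{-1}\otimes\big(\mathcal F_1\times_{\mathcal F'}(\mathcal N\otimes\mathcal F)\big)$$
is locally free on $X^\circ$, and has a map to $\mathcal F$ which is onto on $X^\circ$.

The cokernel of this map is killed by $\mathcal O(-kD)$ for some $k$. Thus the image of $\mathcal F_2(kD)\to\mathcal F(kD)$ contains the image of $\mathcal F\to\mathcal F(kD)$. The fibre product $\mathcal F_2(kD)\times_{\mathcal F(kD)}\mathcal F$ therefore maps onto $\mathcal F$, and it agrees with $\mathcal F_2$ on $X^\circ$. ∎

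Now fix a finite sum $D$ of distinct fibres. Let $\Omega$ be the preimage of a union of small disjoint discs around the points of $f(D)$. Let $t$ be an equation of $D$ on $\Omega$, and let $L$ be a line bundle which is $f$-ample near $\overline\Omega$. For $m,k\ge1$ put
$$P_{m,k}=L^{-k}\otimes\mathcal O_{mD}.$$
This is a coherent sheaf on $X$. On $\Omega$ it is the cone of $t^m:L^{-k}\to L^{-k}$.

**3.2 Lemma.** *If $L^k$ is generated by sections on $\Omega$, then $P_{m,k}$ is a quotient of a vector bundle on $X$.*

**Proof.** Choose a surjection $\mathcal O_X^r\to L^k|_{mD}$. Its kernel $E$ is locally free, since $L^k|_{mD}$ has projective dimension one. The bundle $E$ maps onto
$$M=\ker(\mathcal O_{mD}^r\to L^k|_{mD}),$$
which is locally free on $mD$ of rank $r-1$ and has determinant $P_{m,k}$. So $\bigwedge^{r-1}E$ maps onto $P_{m,k}$. ∎

The next argument works with the dual complex, in the spirit of Horrocks [Ho64].

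**3.3 Proposition.** *A coherent sheaf $\mathcal F$ on $X$ which is locally free outside $D$ is a quotient of a vector bundle.*

**Proof.** Call a bounded complex $G$ with coherent cohomology *admissible* if

- $\mathcal H^i(G)$ is supported on $D$ for all $i\ge1$, and
- $H^i(G\otimes^{\mathbf L}\mathbf C_x)=0$ for all $i<0$ and all $x\in X$.

The complex $G_0=R\mathcal Hom(\mathcal F,\mathcal O_X)$ is admissible, because $G_0\otimes^{\mathbf L}\mathbf C_x=R\mathrm{Hom}(\mathcal F,\mathbf C_x)$.

(1) Let $G$ be admissible, with top cohomology sheaf in degree $d\ge1$. Choose $m$ with $t^m\mathcal H^d(G)=0$. For $k\gg0$, Serre vanishing over the discs gives
$$\mathrm{Hom}_\Omega(L^{-k}[-d],G)=H^0(\Omega,\mathcal H^d(G)\otimes L^k),$$
and these sections generate $\mathcal H^d(G)\otimes L^k$. This group is killed by $t^m$, so each of its elements factors through $P_{m,k}[-d]$.

Since $P_{m,k}$ is supported on $D$, morphisms out of it in the derived categories of $\Omega$ and of $X$ are the same. We obtain on $X$ a morphism
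$$Q[-d]\longrightarrow G,\qquad Q=P_{m,k}^{\oplus s},$$
which is onto on $\mathcal H^d$. If $d=1$, we replace $Q$ by a vector bundle mapping onto it, using (3.2).

(2) Complete this morphism to a triangle
$$Q[-d]\to G\to G'\to Q[1-d].$$
Then $G'$ has cohomology only in degrees $\le d-1$, and its cohomology in positive degrees is supported on $D$.

The complex $Q[1-d]\otimes^{\mathbf L}\mathbf C_x$ lies in degrees $d-2$ and $d-1$ if $d\ge2$, and in degree $0$ if $d=1$. In both cases it has no cohomology in negative degrees. Hence $G'$ is admissible, and
$$H^0(G\otimes^{\mathbf L}\mathbf C_x)\longrightarrow H^0(G'\otimes^{\mathbf L}\mathbf C_x)$$
is injective for every $x$.

(3) Start with $G_0$ and iterate. We arrive at a morphism $G_0\to G$, where $G$ is admissible and has no cohomology in positive degrees. Then $G\otimes^{\mathbf L}\mathbf C_x$ is concentrated in degree $0$ for all $x$, so $G$ is a vector bundle.

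Dualising gives a map $G^*\to\mathcal F$. On the fibre at $x$ it is the transpose of the injection $\mathrm{Hom}(\mathcal F,\mathbf C_x)\to G\otimes\mathbf C_x$. So it is onto by Nakayama's lemma. ∎

**3.4 Proof of Theorem 2.1.** We may assume that $X$ is not projective. If $X$ is of type I, apply (1.7), (3.1) and (3.3).

Let $X$ be of type II over the surface $Y$. If $a(Y)=2$, then $X$ is projective. If $a(Y)=1$, compose with the algebraic reduction of $Y$. The general fibre of the composite is Moishezon over a curve, so $X$ is of type I.

Suppose that $a(Y)=0$. Then $Y$ is bimeromorphic to a torus or a K3 surface. Contracting all curves on this minimal model, we may assume that $Y$ is a normal surface without curves and with at most rational double points. Such a surface is Kähler [Fu83b].

The map $g:X\dashrightarrow Y$ is holomorphic. Indeed, the fibres of a projective modification of $X$ are connected projective varieties, and so are contracted in $Y$. The direct image of a relatively big line bundle on a modification has a $g$-big double dual. By (1.5.iii) there is therefore a $g$-ample line bundle $L$ on $X$.

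For $k\gg0$, a coherent sheaf $\mathcal F$ is a quotient of $L^{-k}\otimes g^*g_*(\mathcal F\otimes L^k)$. We conclude by Proposition 7.2, which says that $Y$ has the resolution property. ∎

## 4. Isolated zeros and isotrivial torus fibrations

**4.1 Lemma.** *Let $S$ be a smooth non-algebraic compact surface. If a vector bundle $V$ on $S$ has a section with an isolated zero, then $\mathrm{ch}_2(V)<0$.*

**Proof.** Every line bundle on $S$ has $c_1^2\le0$. By Bănică and Le Potier [BLP87], every vector bundle $K$ of rank $r$ on $S$ satisfies
$$\Delta(K)=2rc_2(K)-(r-1)c_1(K)^2\ge0.$$
Hence $\mathrm{ch}_2(K)=(c_1(K)^2-\Delta(K))/2r\le0$.

The section gives an exact sequence
$$0\to K\to V^*\to\mathcal I_Z(-R)\to0,$$
where $K$ is locally free, $R$ is an effective divisor or zero, and $Z$ is finite and non-empty. Thus
$$\mathrm{ch}_2(V)=\mathrm{ch}_2(K)+\tfrac12R^2-\mathrm{length}(Z)<0.\qquad∎$$

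**4.2 Notation.** Let $X$ be compact Kähler. A rational Hodge substructure $H\subset H^1(X)$ defines a quotient torus $T_H$ of $\mathrm{Alb}(X)$. We write $a_H:X\to T_H$ for the induced map, so that $a_H^*H^1(T_H)=H$.

The following lemma is due to Fujiki [Fu83]; see [CP00, 6.7] for a proof through the untwisted model. We recall why it holds.

**4.3 Lemma.** *Let $f:X\to B$ be a fibration of compact Kähler manifolds with $B$ projective. Assume that the general fibres are bimeromorphic to a fixed torus $T$. Then there are a generically finite Galois cover $\tilde B\to B$ with group $G$, with $\tilde B$ smooth and projective, and a $G$-equivariant Kähler desingularisation $\tilde X$ of the main component of $X\times_B\tilde B$, such that*
$$0\to H^1(\tilde B)\to H^1(\tilde X)\to H^1(T)\to0$$
*is exact.*

**Proof.** The monodromy on $H^1(T,\mathbf Z)$ preserves the Hodge structure, which is constant. It also preserves the hermitian form defined by a Kähler class of $X$. So the monodromy is finite, and we choose $\tilde B$ to make it trivial. Surjectivity is then the invariant cycle theorem. Exactness in the middle holds because a holomorphic 1-form vanishing on the general fibre comes from the base. ∎

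## 5. Case $a(X)=n-1$

In this section $X$ is compact Kähler with $a(X)=n-1\geq 2$. After a modification, the algebraic reduction is a fibration $f:X\to B$ onto a projective manifold, and its general fibre $E$ is an elliptic curve [Ue75]. We distinguish two cases according to the $j$-invariant.

**5.1 Proposition.** *If $j$ is not constant, then $X$ is of type I.*

**Proof.** After further modifications, $j:B\to\mathbf P_1$ is holomorphic. Let $B\to C$ be its Stein factorisation, and let $B_c$ and $X_c$ be the fibres over a general point $c$.

(1) We claim that every holomorphic 2-form $\sigma$ on $X$ restricts on $X_c$ to a pull-back from $B_c$; compare [CP00, sect. 5]. Over a small ball $U$ in the smooth locus of $f$, write $X_U=(U\times\mathbf C)/(\mathbf Z+\tau\mathbf Z)$ and
$$\sigma=\theta\wedge dz+\beta,$$
where $\theta$ and $\beta$ involve only differentials from $U$.

Invariance under the lattice shows that $\theta$ is periodic in $z$, hence independent of $z$. It also gives
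$$\beta(z+1)=\beta(z),\qquad \beta(z+\tau)+\theta\wedge d\tau=\beta(z).$$
So $\partial\beta/\partial z$ is periodic, hence constant in $z$, and it vanishes by the first equation. Therefore $\beta$ is independent of $z$, and $\theta\wedge d\tau=0$.

Along $B_c$ the function $\tau$ is locally constant and $d\tau\ne0$. So $\theta|_{B_c}=0$, and $\sigma|_{X_c}=f^*\beta$ over a dense open subset of $B_c$. For a Kähler form $\omega$, the form $\beta$ is a constant multiple of $f_*(\sigma\wedge\omega|_{X_c})$. The latter is a closed current of type $(2,0)$ on $B_c$, hence a holomorphic form. This proves the claim.

(2) We now argue as in [CH24]. Take $\lambda\in H^2(X)$ of degree $e>0$ on $E$, and restrict it to $X_c$. By (1),
$$\lambda=f^*\beta+\eta+f^*\bar\beta$$
with $\eta$ of type $(1,1)$. Hence $f_*(\lambda^2)=2e(\beta+\bar\beta)+f_*(\eta^2)$. So the rational class
$$\lambda-\tfrac1{2e}f^*f_*(\lambda^2)$$
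on $X_c$ has type $(1,1)$ and degree $e$ on $E$. Thus $X_c\to B_c$ is Moishezon, and $X_c$ is projective. ∎

**5.2 Proposition.** *If $j$ is constant and $X$ has property (Z), then $X$ is of type I.*

**Proof.** (1) *Reduction to trivial monodromy.* Take $\tilde X$ as in (4.3). It has (Z) and is not projective. If $\tilde X$ is of type I, its fibration over a curve is unique by (1.7). The group $G$ therefore permutes the fibres, and $X$ is of type I. So we may assume that
$$0\to H^1(B)\to H^1(X)\to H^1(E)\to0$$
is exact.

(2) *Choice of a point.* Consider a rational Hodge substructure $A\subset H^1(B)$ with $\dim a_A(B)\ge2$. Let $M$ be the pull-back to $B$ of a very ample line bundle on the abelian variety $T_A$, and let $H$ be very ample on $B$.

Cut $B$ by $n-3$ general members of $|H|$ to get a surface, and then by a general member of $|M|$ to get a curve $\Gamma$. The bundle $M$ is nef and big on the surface. By Bertini's theorem, $\Gamma$ and $X_\Gamma=f^{-1}(\Gamma)$ are smooth and connected. By the Lefschetz theorem and Ramanujam vanishing, $H^1(B)\to H^1(\Gamma)$ is injective. The exact sequence in (1) then shows that
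$$H^1(X)\longrightarrow H^1(X_\Gamma)$$
is injective.

It follows that $X_\Gamma$ is not algebraic. Otherwise $H^1(X)$ would be polarisable, and $\mathrm{Alb}(X)$ would be an abelian variety. Since $X\to B\times\mathrm{Alb}(X)$ is generically finite onto its image, $X$ would be projective.

These curves $\Gamma$ cover a dense Zariski open set $U_A\subset B$. There are only countably many $A$. So by (Z) there is a vector bundle $V$ on $X$, with a section having an isolated zero $p$, such that $f(p)\in U_A$ for all such $A$.

(3) *The Hodge class.* Put
$$\gamma=-\mathrm{ch}_2(V)\in H^4(X),\qquad \delta=f_*\gamma\in H^2(B).$$
From now on let
$$A=\ker\big(\delta\cup\,:H^1(B)\to H^3(B)\big).$$
We claim that $\dim a_A(B)\le1$. If not, choose a curve $\Gamma$ as in (2) through $f(p)$. The class $c_1(M)$ lies in the image of $\bigwedge^2A$, so $\delta\cup c_1(M)=0$. Hence
$$\gamma\cdot X_\Gamma=\delta\cdot M\cdot H^{n-3}=0.$$
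But $X_\Gamma$ is a non-algebraic surface through $p$, and this contradicts (4.1).

(4) *Partial splitting.* The map
$$\psi:H^1(X)\to H^3(B),\qquad \psi(\alpha)=f_*(\gamma\cup\alpha),$$
is a morphism of Hodge structures up to a Tate twist. On $H^1(B)$ it is cup product with $\delta$. As $H^3(B)$ is polarisable, there is a projection $\pi$ of Hodge structures from $H^3(B)$ onto $\delta\cup H^1(B)$. Then $H'=\ker(\pi\circ\psi)$ fits into an exact sequence
$$0\to A\to H'\to H^1(E)\to0.$$
So $a_{H'}:X\to T_{H'}$ is non-constant on $E$, and it lies over $a_A:B\to T_A$. The fibres of $T_{H'}\to T_A$ are one-dimensional.

If $a_A(B)$ is a point, then $A=0$ and $T_{H'}$ is an elliptic curve. In that case $X\to B\times T_{H'}$ is generically finite, which is impossible as $X$ is not projective.

So $a_A(B)$ is a curve. Let $B\to C$ be the Stein factorisation of $a_A$. For general $c\in C$, the map $a_{H'}$ sends $X_c$ onto an elliptic curve $E'$, and $X_c\to B_c\times E'$ is generically finite. Hence $X_c$ is projective. ∎

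The use of a Hodge class to split $H^1$ is related to Lin's work on the dual Kähler cone [Li25].

## 6. Threefolds with $a(X)\le1$

**6.1 Proposition.** *Let $f:X\to C$ be a fibration of a compact Kähler threefold over a curve, whose general fibres are bimeromorphic to a fixed non-algebraic torus $T$. If $X$ has (Z), then $X$ is of type II.*

**Proof.** Choose a vector bundle $V$ with a section having an isolated zero on a smooth fibre $F$. By (4.1), the class $\gamma=-\mathrm{ch}_2(V)$ has degree $e=\gamma\cdot F>0$.

Take $\tilde f:\tilde X\to\tilde C$ and $G$ as in (4.3), and let $\tilde\gamma$ be the pull-back of $\gamma$. The morphism of Hodge structures
$$\psi:H^1(\tilde X)\to H^1(\tilde C),\qquad\psi(\alpha)=\tilde f_*(\tilde\gamma\cup\alpha),$$
commutes with $G$, and it is multiplication by $e$ on $H^1(\tilde C)$. So $H'=\ker\psi$ is $G$-invariant and maps isomorphically onto $H^1(T)$.

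Hence $G$ acts on the 2-torus $T_{H'}$ by affine maps, and
$$(a_{H'},\tilde f):\tilde X\to T_{H'}\times\tilde C$$
is equivariant and generically finite. It induces a dominant meromorphic map $X\dashrightarrow(T_{H'}/G)\times C$. Now apply (1.3.2). ∎

**6.2 Proposition.** *Let $T$ be a 3-torus with $a(T)=0$. Then no smooth modification $\mu:T'\to T$ has property (Z).*

**Proof.** Suppose that $T'$ has (Z). Take a vector bundle $V$ with a section having an isolated zero over a general point $p\in T$. Then $\mathcal F=(\mu_*V^*)^{**}$ is locally free wherever $\mu$ is an isomorphism. The section gives a map $u:\mathcal F\to\mathcal O_T$ whose image $\mathcal I$ is $\mathfrak m_p$-primary at $p$.

Since $a(T)=0$, the torus $T$ has no divisors, and no subtorus of dimension 2. There are two cases.

**(1) $T$ contains no elliptic curve.** A curve would generate an abelian subvariety, so all proper analytic subsets of $T$ are finite. We adapt the argument of [Vo02, Appendix].

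Call a torsion free sheaf *irreducible* if it has no non-zero subsheaf of smaller rank. Let $\mathcal G$ be irreducible and reflexive, of rank $r$. Then $\mathcal G$ is stable for every Kähler class $\omega$. By Bando and Siu [BS94],
$$\Delta(\mathcal G)\cdot\omega\ge0,\qquad\text{where }\ \Delta=2rc_2-(r-1)c_1^2,$$
and equality implies that $\mathcal G$ is locally free.

Let $\hat T$ be the dual torus. Under the identification $H^4(T)=\bigwedge^2H_1(T)=H^2(\hat T)$, the class $\Delta(\mathcal G)$ is rational of type $(1,1)$. The inequalities for all $\omega$ say that it is semipositive. If it were non-zero, $\hat T$ would have a non-trivial abelian quotient, and $T$ would have a non-trivial abelian subvariety. So $\Delta(\mathcal G)=0$, and $\mathcal G$ is locally free.

Choose a filtration $0=\mathcal K_0\subset\dots\subset\mathcal K_l=\ker u$ with irreducible quotients $\mathcal G_i=\mathcal K_i/\mathcal K_{i-1}$. All the sheaves $\mathcal F/\mathcal K_i$ are torsion free. We show by induction that they have depth at least 2 at $p$. This is clear for $i=0$.

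Assume it for $i-1$, and consider
$$0\to\mathcal G_i\to\mathcal F/\mathcal K_{i-1}\to\mathcal F/\mathcal K_i\to0.$$
This sequence shows that $\mathcal G_i$ has depth at least 2 at $p$. Since $\mathcal G_i^{**}/\mathcal G_i$ has finite length, $\mathcal G_i$ coincides at $p$ with the vector bundle $\mathcal G_i^{**}$. So $\mathcal G_i$ has depth 3 at $p$, and the same sequence gives $\mathrm{depth}_p(\mathcal F/\mathcal K_i)\ge2$.

For $i=l$ we get $\mathrm{depth}_p\,\mathcal I\ge2$. This is a contradiction, since an $\mathfrak m_p$-primary ideal has depth 1.

**(2) $T$ contains an elliptic curve $E$.** Let $\pi:T\to S=T/E$ be the quotient map. The torus $S$ has no curves, so every proper analytic subset of $T$ lies in finitely many fibres of $\pi$. Let $S^\circ$ be the complement of a finite set such that $\mu$ is an isomorphism over $\pi^{-1}(S^\circ)$. We may assume that $\pi(p)\in S^\circ$.

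Every line bundle $L$ on $T$ has degree zero on $E$. Otherwise $x\mapsto(t_x^*L\otimes L^{-1})|_E$ would be a non-constant map from $T$ to $\mathrm{Pic}^0(E)$. Taking determinants, we see that every coherent sheaf has degree zero on the general fibre of $\pi$.

We claim that $\pi_*(\mathcal F\otimes\xi)=0$ for some $\xi\in\mathrm{Pic}^0(T)$. Suppose not. Put $r=\mathrm{rk}\,\mathcal F$, and choose $\xi_0,\dots,\xi_r$ with pairwise distinct restrictions to $E$. Let $\mathcal F'$ be the image of the evaluation map
$$\bigoplus_i\xi_i^{-1}\otimes\pi^*\pi_*(\mathcal F\otimes\xi_i)\longrightarrow\mathcal F.$$
On a general fibre, $\mathcal F'$ is a vector bundle of degree zero and a quotient of a direct sum of copies of the $\xi_i^{-1}$. It is therefore itself such a direct sum. Each $\xi_i^{-1}$ maps non-trivially to it, and so occurs as a summand. Thus $\mathrm{rk}\,\mathcal F'>r$, which is absurd.

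Fix such a $\xi$. On the fibres over $S^\circ$ we have $\chi(\mathcal F\otimes\xi)=0$. So $R\pi_*(\mathcal F\otimes\xi)$ is given, locally on $S^\circ$, by a square matrix which is generically invertible. Hence the support of $R^1\pi_*(\mathcal F\otimes\xi)$ in $S^\circ$ is a divisor or empty. This support is a proper analytic subset of $S$, hence finite, and so it does not meet $S^\circ$.

On the other hand, restrict $u$ to the fibre through $p$. There it is non-zero and vanishes at $p$. So on this fibre $\mathcal F\otimes\xi$ has a quotient line bundle of negative degree, and its $H^1$ is non-zero. This is a contradiction. ∎

**6.3 Proof of Theorem 2.2 and Corollary 2.3.** We have (3) ⇒ (1) by (2.1), and (1) ⇒ (2) by the observation after (1.4). Assume (2). Property (Z) passes to modifications of $X$.

If $a(X)=n-1$, then $X$ is of type I by (5.1) and (5.2). The fibration is holomorphic on $X$ by (1.7). This also proves the last assertion of the theorem.

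Let $n=3$. By (1.3.1) and (1.3.3) we may assume that $a(X)\le1$ and that $X$ is not uniruled. We go through the cases of (1.6).

- In case (i), a modification of the torus maps generically finitely onto $X$, and so has (Z). This contradicts (6.2).
- In case (ii), $X$ maps dominantly to $(S/G)\times(C/G)$. It is of type II by (1.3.2).
- In case (iii), $X$ is of type I.
- In case (iv), $X$ is of type II by (6.1).

This proves (2.2). Corollary 2.3 follows, since condition (3) is bimeromorphically invariant and holds for uniruled threefolds. ∎

**6.4 Proof of Corollary 2.4.** A Moishezon subvariety of a torus generates, after translation, an abelian subvariety. So a non-projective torus is of type I if and only if it contains an abelian subvariety of codimension one.

(i) Let $T$ be a 3-torus of type II and not of type I. The general fibres over the surface are curves, and they must be translates of an elliptic curve $E$. A relatively big line bundle gives a line bundle $L$ on $T$ of positive degree on $E$. The map $x\mapsto(t_x^*L\otimes L^{-1})|_E$ restricts to an isogeny on $E$. Hence $T$ is isogenous to $E\times T/E$. Conversely, such a torus is of type II by (1.3.2). Now apply (2.2).

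(ii) Let $A$ be a simple abelian variety of dimension $n-1$, and let $E$ be an elliptic curve. Choose an extension of tori
$$0\to E\to T\to A\to0$$
whose class is not torsion. Such extensions exist because the extension group is uncountable and its torsion subgroup is countable. By Poincaré reducibility $T$ is not projective, so $a(T)=n-1$.

Suppose that $A'\subset T$ is an abelian subvariety of codimension one. It cannot contain $E$, since $A$ is simple and $n\ge3$. So $A'\times E\to T$ is an isogeny, and $T$ is projective, a contradiction. By (2.2), $T$ does not have the resolution property. Its dual contains $\hat A$ in codimension one, and has the resolution property by (2.1). ∎

## 7. Normal surfaces without curves

It remains to prove the result used in (3.4). For smooth surfaces it is Schuster's theorem [Sch82], and for normal algebraic surfaces the analogous statement is in [SV04]. We use the Serre construction, adding general points to remove its obstruction.

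Let $Y$ be a normal compact surface without curves. Every coherent sheaf on $Y$ is then locally free outside a finite set.

**7.1 Lemma.** *Let $\Sigma\supset\mathrm{Sing}\,Y$ be finite. Let $\mathcal A$ and $\mathcal B$ be coherent sheaves, locally free outside $\Sigma$, with $\mathrm{rk}\,\mathcal B>0$. Suppose that an extension of $\mathcal A_y$ by $\mathcal B_y$ is given for each $y\in\Sigma$. Then there is an exact sequence*
$$0\to\mathcal B\to\mathcal M\to\mathcal A'\to0$$
*which induces the given extensions, where $\mathcal M$ is locally free outside $\Sigma$, and $\mathcal A'\subset\mathcal A$ agrees with $\mathcal A$ outside a finite set $Z\subset Y\setminus\Sigma$. The set $Z$ can be chosen to avoid any given finite set.*

**Proof.** Put $\mathcal H=\mathcal Hom(\mathcal A,\mathcal B)$. Let $U$ be a small Stein neighbourhood of a point $y$. An extension of $\mathcal A$ by $\mathcal B$ on $U\setminus\{y\}$ has a class in
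$$H^1(U\setminus\{y\},\mathcal H)=H^2_{\{y\}}(\mathcal H).$$
By the local cohomology sequence, extensions given near the points of $\Sigma\cup Z$ glue with an extension on the complement as soon as the sum of their classes vanishes in $H^2(Y,\mathcal H)$. If $\mathrm{rk}\,\mathcal A=0$, this group is zero and we take $Z=\emptyset$. So assume that $\mathrm{rk}\,\mathcal A=r>0$.

Let $z\notin\Sigma$, with local coordinates $z_1,z_2$. Trivialise $\mathcal A$ and $\mathcal B$ near $z$. Let $\ell:\mathcal A\to\mathcal O$ be the first coordinate, and put $\mathcal A'=\mathfrak m_z\oplus\mathcal O^{r-1}$ near $z$.

For $b\in\mathcal B\otimes\mathbf C_z$, viewed as a constant section, push out the Koszul sequence
$$0\to\mathcal O\to\mathcal O^2\to\mathfrak m_z\to0$$
along $b$. This gives a local extension of $\mathcal A'$ by $\mathcal B$, whose middle term is free if $b\neq0$. Its class in $H^2_{\{z\}}(\mathcal H)$ is $\pm(b\otimes\ell)/z_1z_2$.

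By Serre duality, $H^2(Y,\mathcal H)^*=\mathrm{Hom}(\mathcal H,\omega_Y)$. Up to a non-zero constant, the pairing of this class with $\varphi\in\mathrm{Hom}(\mathcal H,\omega_Y)$ is the value of $\varphi(b\otimes\ell)$ at $z$. Since $\omega_Y$ is torsion free, a non-zero $\varphi$ is non-zero at a general point. So for a sufficiently large general finite set $Z_1$, and general $\ell$ at each of its points, the linear map
$$\bigoplus_{z\in Z_1}\mathcal B\otimes\mathbf C_z\longrightarrow H^2(Y,\mathcal H)$$
is onto.

Let $Z$ be the disjoint union of two such sets. The families $(b_z)_{z\in Z}$ which cancel the classes coming from $\Sigma$ form an affine space. This affine space projects onto each factor $\mathcal B\otimes\mathbf C_z$, because the set not containing $z$ already gives a surjection. Its general element therefore has all $b_z\ne0$, and gives the required sequence. ∎

**7.2 Proposition.** *$Y$ has the resolution property.*

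**Proof.** Let $\mathcal G$ be coherent. Choose a finite set $\Sigma$ outside which $Y$ is smooth and $\mathcal G$ is locally free. For $y\in\Sigma$ choose presentations
$$0\to K_y\to\mathcal O_y^N\to\mathcal G_y\to0,\tag{1}$$
all with the same $N\ge\mathrm{rk}\,\mathcal G+2$. Put $s=N-\mathrm{rk}\,\mathcal G-1\ge1$. By Bourbaki's theorem [Bo65, §4, no. 9], the torsion free module $K_y$ fits into an exact sequence
$$0\to\mathcal O_y^s\to K_y\to J_y\to0,\tag{2}$$
with $J_y$ torsion free of rank one.

Let $\mathcal N=(\bigwedge^{\mathrm{rk}\,\mathcal G}\mathcal G)^*$. Comparing determinants on a punctured neighbourhood of $y$ gives $J_y^{**}\simeq\mathcal N_y$. The module $J_y$ has finite colength in its double dual. So there is a coherent subsheaf $\mathcal J\subset\mathcal N$ with stalks $J_y$ on $\Sigma$, and equal to $\mathcal N$ elsewhere.

Apply (7.1) to $\mathcal A=\mathcal J$, $\mathcal B=\mathcal O_Y^s$ and the extensions (2). We obtain a sheaf $\mathcal K$, locally free outside $\Sigma$, with stalks $K_y$ on $\Sigma$.

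Next apply (7.1) to $\mathcal A=\mathcal G$, $\mathcal B=\mathcal K$ and the extensions (1). We obtain a vector bundle $V$ and a map $V\to\mathcal G$ which is onto outside a finite set $Z$. Repeating this last step with a set disjoint from $Z$ gives a second map $V'\to\mathcal G$. Then $V\oplus V'\to\mathcal G$ is onto. ∎
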